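\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title[Large deviations for critical singular interactions]{Large Deviations for Mean-Field Particle Systems with Critical Singular Interactions, up to the Keller--Segel Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the full dynamical large deviation principle for the empirical measure of Brownian particles on $\mathbb T^d$, $d\ge2$, with a mean-field interaction of scaling-critical singularity. The kernel is the sum of a kernel in the critical Ladyzhenskaya--Prodi--Serrin class and an odd measurable kernel with $|K(z)|\le\Lambda/|z|$. We assume no smallness of $\Lambda$, no gradient structure and no bound on the divergence, but only that the attraction $-z\cdot K(z)$ stays strictly below $2d$ near the origin. The initial configurations need only converge weakly to a density of finite entropy. The rate function is the one predicted by the Dean--Kawasaki equation. The result covers the Keller--Segel particle system for every mass below $8\pi$, stochastic point vortices, and their anisotropic analogues. The threshold $2d$ is sharp. At and above it, we prove the large deviation bounds before concentration of the critical mass and identify the exponential cost of collapse.
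\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the large deviations, as $N\to\infty$, of the empirical measure $\mu^N_t=\frac1N\sum_i\delta_{X_i(t)}$ of the system
\begin{equation}\label{IPS}
dX_i=\frac1N\sum_{j\ne i}V(t,X_i-X_j)\,dt+\sqrt2\,dB_i,\qquad i=1,\dots,N,\quad t\in[0,T],
\end{equation}
on the torus $\T$, $d\ge2$, with a singular kernel $V$. Fluctuating hydrodynamics models \eqref{IPS} by the Dean--Kawasaki equation with noise intensity $\varepsilon=2/N$. Its skeleton equation is the controlled McKean--Vlasov PDE
\begin{equation}\label{sk}
\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\,V*\rho)-\nabla\cdot(\sqrt\rho\,g),\qquad\rho(0)=\rho_0 .
\end{equation}
The resulting prediction is that $\mu^N$ follows a path $\rho$ with probability about $e^{-NI(\rho)}$, where
\begin{equation}\label{rate}
I(\rho)=\frac14\inf\Big\{\|g\|_{L^2([0,T]\times\T)}^2:\ \rho\text{ is a weak solution of \eqref{sk}}\Big\},\qquad\inf\emptyset=\infty .
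\end{equation}
Weak solutions are required to have a time-integrable Fisher information $D(\rho)=4\int|\nabla\sqrt\rho|^2$, and $\rho_0$ is a probability density with finite entropy $H(\rho_0)=\int\rho_0\log\rho_0$.

Wu and Zhang \cite{WZ} proved this large deviation principle for the Dean--Kawasaki equation with correlated noise, when $V$ and $\nabla\cdot V$ satisfy conditions of Ladyzhenskaya--Prodi--Serrin (LPS) type. Their motivation was to compare fluctuating hydrodynamics with the macroscopic fluctuation theory of \eqref{IPS}, and they proposed the large deviations of the particle system as a next step. We take this step, for a class that also contains the Keller--Segel and Biot--Savart kernels. Throughout, $V=K+W$, where $K,W:[0,T]\times\T\to\R^d$ are Borel functions satisfying the following.
\begin{description}
\item[Assumption (A1)] $W\in L^q([0,T];L^p(\T))$, where $\frac dp+\frac2q\le1$, $2\le q<\infty$ and $d<p\le\infty$.
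\item[Assumption (K)] $K(t,-z)=-K(t,z)$ and $|K(t,z)|\le\Lambda/|z|$ for some $\Lambda<\infty$.
\end{description}
The strength of the attraction and the critical mass are
\[
\chi:=\lim_{r\downarrow0}\ \sup_{t\le T,\ |z|\le r}\big(-z\cdot K(t,z)\big)\in[0,\Lambda],\qquad m_c:=\frac{2d}{\chi}\in(0,\infty].
\]
Both assumptions are invariant under parabolic scaling. In general \eqref{sk} has no free energy. Nevertheless, it satisfies the same entropy estimate as the controlled heat equation.

\begin{theorem}[cf. Proposition \ref{p:ent}]\label{t:pde}
Assume (A1), (K) and $\chi<2d$. There is $C=C(V,T)$ such that every weak solution of \eqref{sk} satisfies
\[
\sup_{t\le T}H(\rho_t)+\int_0^TD(\rho_t)\,dt\le C\big(1+H(\rho_0)+\|g\|_{L^2}^2\big).
\]
\end{theorem}

Let $\cP$ be the space of probability measures on $\T$ with the Wasserstein distance $\mathcal W_1$, and let $\cX=C([0,T];\cP)$. In the next two theorems, $\mu^N$ comes from any weak solution of \eqref{IPS}, or of a version of \eqref{IPS} with a cutoff removed at an arbitrary speed. The initial configurations are arbitrary, subject to $\mu_0^N\to\rho_0$. Definition \ref{d:part} gives the precise setting. Our main result is the following.

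\begin{theorem}[cf. Section \ref{s:ldp}]\label{t:main}
Assume (A1), (K) and $\chi<2d$. Then $I$ has compact sublevel sets in $\cX$, and for all open $G\subset\cX$ and closed $F\subset\cX$,
\begin{align}
\liminf_{N\to\infty}\frac1N\log\PP(\mu^N\in G)&\ge-\inf_GI,\label{LB}\\
\limsup_{N\to\infty}\frac1N\log\PP(\mu^N\in F)&\le-\inf_FI.\label{UB}
\end{align}
\end{theorem}

To describe stronger attraction, let $\Theta_r(\mu)$ be the smoothed maximal mass of $\mu$ in a ball of radius $r$, defined in \eqref{theta}. Put
\begin{align*}
\cO(m,R)&:=\Big\{\mu\in\cX:\ \sup_{t\le T}\Theta_R(\mu_t)\le m\Big\},\\
\cJ(m,r)&:=\frac14\inf\Big\{\|g\|_{L^2}^2:\ S\le T,\ \rho\text{ is a weak solution of \eqref{sk} on }[0,S],\ \Theta_r(\rho_S)>m\Big\}.
\end{align*}

\begin{theorem}[cf. Sections \ref{s:ldp} and \ref{s:col}]\label{t:super}
Assume (A1) and (K), with $\chi$ arbitrary.
\begin{enumerate}
\item[(i)] The bound \eqref{LB} holds for every open set. The bound \eqref{UB} holds for every closed subset of $\cO(m,R)$, whenever $m<m_c$.
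\item[(ii)] The limit $\cJ=\lim_{r\downarrow0}\cJ(m,r)\in[0,\infty]$ is the same for all $0<m<m_c\wedge1$, and
\[
\lim_{r\downarrow0}\limsup_{N\to\infty}\frac1N\log\PP\Big(\sup_{t\le T}\Theta_r(\mu^N_t)>m\Big)=-\cJ .
\]
The same holds with $\liminf_N$ in place of $\limsup_N$.
\item[(iii)] Suppose that $V(t,z)+\chi z/|z|^2$ is bounded. Then $\cJ<\infty$ if and only if $\chi\ge2d$. For these kernels, the conclusion of Theorem \ref{t:main} holds if and only if $\chi<2d$.
\end{enumerate}
\end{theorem}

By (ii), concentrating an arbitrarily small fraction of the particles at a point costs as much as concentrating any fraction below the critical one. We make no claim about the large deviations after a collapse.

\subsection{Applications}
\textbf{(1) Keller--Segel particles and vortices.} Let $d=2$, let $-\Delta\mathcal G=\delta_0-1$, and let $V=a\nabla\mathcal G+b\nabla^\perp\mathcal G$. Then $\chi=a^+/2\pi$. Theorem \ref{t:main} applies for all $a<8\pi$ and all $b\in\R$, and its conclusion fails for $a\ge8\pi$, $b=0$. It also applies to any anisotropic kernel that equals $\Omega(z/|z|)/|z|$ near the origin and is bounded elsewhere, if $\Omega$ is odd, bounded and measurable with $\inf_{|\omega|=1}\omega\cdot\Omega(\omega)>-2d$.

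\textbf{(2) Consistency with fluctuating hydrodynamics.} For $K=0$, the function $2I$ is the rate function of \cite{WZ}, whose speed is $1/\varepsilon=N/2$. Thus the particle system and the Dean--Kawasaki equation have the same exponential rates for every kernel treated there. On the particle side, the assumption of \cite{WZ} on $\nabla\cdot V$ is not needed.

\textbf{(3) Mean-field limit.} For every $\chi$, the empirical measure converges to the solution of the McKean--Vlasov equation as long as that solution exists, with exponentially small probability of error (Corollary \ref{c:lln}). No bound on the energy or entropy of the initial particle law is required.

\subsection{Key ideas and technical comments}
The proof uses neither a microscopic free energy nor uniqueness for \eqref{sk} with a rough control. It has four ingredients.

(1) \emph{An occupation estimate for pairs.} Until a small fixed mass gathers in a small ball, the differences $X_i-X_j$ satisfy a Krylov estimate that is uniform in $N$ (Proposition \ref{p:kry}). The oddness of $K$ bounds the three-body terms by a maximal function times the local mass, so they can be absorbed.

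(2) \emph{Regularity of the limits.} Limit points of controlled particle systems are at first only measure-valued. Small local mass forces them to have integrable Fisher information (Proposition \ref{p:reg}).

(3) \emph{A backward virial argument.} A lump of mass below $m_c$ spreads unless it is pushed. Hence the inverse of the concentration radius at time $t$ is bounded by the maximal function in time of the control. The $L^2$ maximal theorem then gives Theorem \ref{t:pde}. This is the only ingredient in which $\chi$ enters.

(4) \emph{A feedback control.} For the lower bound, the control cancels a smooth approximation of the interaction. The remainder is small uniformly on sets of bounded entropy and Fisher information.

Several of the tools are classical. Symmetrization of odd kernels goes back to Delort and Schochet \cite{De,Sch}. Local second moments and small-mass regularity are standard for the Keller--Segel equation \cite{SS,LSV}, and Wei \cite{Wei} used a monotonicity formula in place of the free energy. Occupation estimates through a backward heat equation follow Krylov and R\"ockner \cite{KR}. The pointwise maximal inequality for difference quotients is used as in \cite{CDL}. The representation of finite entropy by a drift is due to F\"ollmer \cite{Fo}; we use the proof of L\'eonard \cite{Le}.

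\subsection{Comments on the literature}
For regular kernels, the large deviations of \eqref{IPS} are due to Dawson and G\"artner \cite{DG}; see also \cite{BDF}. Hoeksema, Holding, Maurelli and Tse \cite{HHMT} treated singular kernels, including the subcritical range $\frac dp+\frac2q<1$, by a change of measure from independent particles. This requires square integrability, which $1/|z|$ lacks in the plane. Chen and Ge \cite{CG} treated the Biot--Savart kernel in a class of finite energy. Hess-Childs \cite{HC} studied repulsive Riesz-type flows. We know of no earlier dynamical large deviation principle for the attractive Keller--Segel particle system, at any positive mass.

On the side of the Dean--Kawasaki equation, the theory of Fehrman and Gess \cite{FG} was extended to LPS kernels in \cite{WZ}. Ji, Sun and Wu \cite{JSW} obtained an upper bound and a restricted lower bound for Biot--Savart and Keller--Segel kernels. Ji \cite{Ji} proved the full principle in the mass-subcritical regime.

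The law of large numbers has a longer history. For vortices see \cite{FHM,JW}. For Keller--Segel particles see \cite{FJ,BJW,Ta}, and \cite{FT} for their collisions and explosion. Recent results on general singular forces are in \cite{NS}.

\subsection{Structure of the paper}
Section \ref{s:pre} fixes the setting and collects functional inequalities. Section \ref{s:pde} studies \eqref{sk}, and Section \ref{s:con} studies the controlled particle system. The large deviation bounds are proved in Section \ref{s:ldp}. Section \ref{s:col} deals with collapse.

\section{Preliminaries}\label{s:pre}
\subsection{Notations}
We identify $z\in\T=\R^d/\mathbb Z^d$ with its representative in $[-\frac12,\frac12)^d$. Balls $B(x,r)$ are open, and $s'$ is the exponent conjugate to $s$. The functionals $H$ and $D$ are extended to $\cP$ by $+\infty$. They are nonnegative, convex and lower semicontinuous. Relative entropy is denoted by $\cH(\cdot|\cdot)$. For a path $\mu$ on $[0,S]$ we write
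\[
\|b\|_\mu^2=\int_0^S\!\!\int|b|^2\,d\mu_t\,dt .
\]

By lowering $q$, we may and do assume that $\frac dp+\frac2q=1$. A \emph{majorant} is a nonnegative function $\overline W\in L^q_tL^p_x$. When $p=\infty$, the spatial norm is the supremum and majorants are taken to depend on $t$ only. In all cases
\begin{equation}\label{tail}
\|\overline W\mathbf 1_{\{\overline W>n\}}\|_{L^q_tL^p_x}\to0\quad\text{as }n\to\infty .
\end{equation}

Fix a radially nonincreasing $\zeta\in C_c^\infty(B(0,2);[0,1])$ on $\R^d$, equal to $1$ on the closed unit ball. All radii $r,R$ lie in $(0,r_0]$, where $r_0=1/20$. Set
\begin{equation}\label{theta}
\Theta_r(\mu):=\max_{x\in\T}\int\zeta\Big(\frac{y-x}r\Big)\mu(dy).
\end{equation}
This is continuous in $\mu$ and nondecreasing in $r$. It does not increase under convolution with a probability measure. The entropy inequality gives
\begin{equation}\label{thH}
\Theta_r(\rho)\le C\,\frac{1+H(\rho)}{\log(1/r)} .
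\end{equation}

Let $k_\delta$ be the periodization of the probability density $c\,\delta^{-d}(1+|x/\delta|^2)^{-(d+2)/2}$. For $j=1,2$ and $1\le s\le\infty$,
\begin{equation}\label{k}
|\nabla^jk_\delta|\le C\delta^{-j}k_\delta,\quad k_\delta*k_\delta\le Ck_\delta,\quad\int_{B(0,\delta)}k_\delta\ge C^{-1},\quad\|k_\delta*f-f\|_s\le C\delta\|\nabla f\|_s .
\end{equation}

We also fix smooth kernels $V_n=K_n+W_n$ and a majorant $W_*$ such that
\begin{equation}\label{Vn}
K_n\to K\ \text{ and }\ W_n\to W\ \text{ a.e.},\qquad|K_n|\le C_d\Lambda/|z|,\qquad|W_n|\le W_* .
\end{equation}
These are obtained by mollification in space and time. If $p<\infty$, pass to a subsequence that converges rapidly in norm. If $p=\infty$, use the maximal function of $t\mapsto\|W_t\|_\infty$.

\subsection{The particle system}
\begin{definition}\label{d:part}
Let $V^N=K^N+W^N$, where each $K^N$ satisfies (K) with the same $\Lambda$, each $|W^N|$ is bounded by the same majorant $\overline W$, and $K^N\to K$, $W^N\to W$ a.e. Fix $\bar m>0$ and numbers $r_N\ge0$ with $r_N\to0$. For each $N$, let $X_1,\dots,X_N$ be continuous adapted processes on a filtered probability space carrying independent Brownian motions $B_1,\dots,B_N$. Let $\tau^N$ be the first time at which a closed ball of radius $r_N$ contains at least $\bar mN$ particles. We require that:
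\begin{enumerate}
\item[(a)] almost surely, for all $t\le T$ with $t<\tau^N$,
\[
\sum_{i\neq j}\int_0^t\big(|K^N|+|W^N|^{3/2}\big)(s,X_i-X_j)\,ds<\infty,
\]
and \eqref{IPS} holds on $[0,t]$ with kernel $V^N$;
\item[(b)] $\operatorname{ess\,sup}\mathcal W_1(\mu_0^N,\rho_0)\to0$, where $H(\rho_0)<\infty$.
\end{enumerate}
\end{definition}

The choice $V^N=V$ is allowed. So are bounded truncations or mollifications of $V$, for which global weak solutions always exist by Girsanov's theorem. The equation is not imposed after $\tau^N$, so systems that explode are included, with any continuous extension. All results hold along subsequences of $N$ as well.

Throughout, $\eta\in(0,\bar m)$ is a small mass threshold. It is chosen, in terms of $d,p,\Lambda,T$ only, so that the terms with a factor $\Lambda\eta$, $\Lambda\sqrt\eta$ or $\Lambda^2\eta$ below can be absorbed. Any smaller value works equally well.

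\subsection{A priori estimates}
Let $\kappa_r(z)=|z|^{-1}\mathbf 1_{\{|z|\le r\}}$.

\begin{lemma}\label{l:int}
Let $\rho\in\cP$ with $D=D(\rho)<\infty$. For $0<\delta\le r\le r_0$ and any $d<p\le\infty$,
\begin{gather}
\iint_{|x-y|\le\delta}\rho(x)\rho(y)\le C\delta^2\,\Theta_r(\rho)\,(D+r^{-2}),\label{i1}\\
\int\rho\,(\kappa_r*\rho)^2\le C\,\Theta_r(\rho)\,(1+D),\label{i2}\\
\int\rho|b|^2\le C\|b\|_p^2\,(1+D)^{d/p},\qquad\|\nabla\rho\|_{p'}\le C(1+D)^{\frac12+\frac d{2p}} .\label{i3}
\end{gather}
In particular, if $|U|\le\Lambda'/|z|+\overline W$, then
\begin{equation}\label{i4}
\int\rho\,(|U_t|*\rho)^2\le C\Lambda'^2\big(\Theta_r(\rho)(1+D)+r^{-2}\big)+C\|\overline W_t\|_p^2\,(1+D)^{d/p}.
\end{equation}
\end{lemma}

\begin{proof}
Let $f\ge0$ on $\R^d$ have mass $m$. Sobolev's inequality gives $\|f\|_{d'}\lesssim\|\nabla f\|_1\le(mD(f))^{1/2}$. By interpolation, $\|f\|_{(3d/2)'}\lesssim m^{2/3}D(f)^{1/3}$. The Young and Hardy--Littlewood--Sobolev (HLS) inequalities then give
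\[
\iint_{|x-y|\le\delta}f(x)f(y)\lesssim\delta^2\|f\|_{d'}^2\lesssim\delta^2mD(f),\qquad\int f\,(|\cdot|^{-1}*f)^2\lesssim\|f\|^3_{(3d/2)'}\lesssim m^2D(f).
\]
Cover $\T$ by balls $B(x_k,r)$ such that the balls $B_k=B(x_k,4r)$ have bounded overlap. Apply these bounds to $f_k=\rho\,\zeta((\cdot-x_k)/2r)^2$. Its mass is at most $\rho(B_k)\lesssim\Theta_r(\rho)$, and
\[
D(f_k)\lesssim\int_{B_k}|\nabla\sqrt\rho|^2+r^{-2}\rho(B_k).
\]
Summing over $k$ proves \eqref{i1}. It also proves \eqref{i2}, because
\[
\sum_k\rho(B_k)^2\lesssim\iint_{|x-y|\le8r}\rho(x)\rho(y)\lesssim r^2\|\rho\|_{d'}^2\lesssim r^2(1+D).
\]
As in \cite{WZ}, \eqref{i3} follows from H\"older's inequality and the Gagliardo--Nirenberg bound $\|\rho\|_{(p/2)'}\lesssim(1+D)^{d/p}$. Finally, \eqref{i4} follows from $|z|^{-1}\le\kappa_r+r^{-1}$ and $\|\overline W_t*\rho\|_p\le\|\overline W_t\|_p$.
\end{proof}

\begin{lemma}\label{l:ent}
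Let $\mu\in C([0,S];\cP)$ solve $\partial_t\mu=\Delta\mu-\nabla\cdot(\mu b)$ with $b\in L^1(\mu_t\,dt)$. Put $\rho^\delta=k_\delta*\mu$ and $\psi^\delta=k_\delta*\log\rho^\delta$. Then
\begin{gather}
\frac d{dt}H(\rho^\delta)+D(\rho^\delta)=\int\nabla\psi^\delta\cdot b\,d\mu,\label{e1}\\
|\nabla^j\psi^\delta|\le C\delta^{-j}\ (j=1,2),\qquad\int|\nabla\psi^\delta|^2d\mu\le D(\rho^\delta),\qquad\int|\nabla\psi^\delta|^2\rho^\delta\le CD(\rho^\delta).\label{e2}
\end{gather}
Moreover, for $t\le S$,
\begin{equation}\label{e3}
H(\mu_t)+\frac12\int_0^tD(\mu_s)\,ds\le H(\mu_0)+\frac12\|b\|_\mu^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\rho^\delta$ is smooth in space, bounded below and absolutely continuous in time, so \eqref{e1} is the chain rule. The bounds \eqref{e2} follow from \eqref{k} and $|\nabla\psi^\delta|^2\le k_\delta*|\nabla\log\rho^\delta|^2$. For \eqref{e3}, apply Young's inequality in \eqref{e1}, use $H(\rho_0^\delta)\le H(\mu_0)$, and let $\delta\to0$.
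\end{proof}

Let $\mathcal A_L$ be the set of paths $\rho\in C([0,S];\cP)$, $S\le T$, with $\sup_tH(\rho_t)+\int_0^SD(\rho_t)\,dt\le L$.

\begin{lemma}\label{l:cont}
(i) We have $\sup_{\rho\in\mathcal A_L}\|(V-V_n)*\rho\|_\rho\to0$ as $n\to\infty$.

(ii) If $\rho^k\in\mathcal A_L$ and $\rho^k\to\rho$ in $\cX$, then $\rho\in\mathcal A_L$, and
\[
\sqrt{\rho^k}\to\sqrt\rho,\qquad\sqrt{\rho^k}\,V*\rho^k\to\sqrt\rho\,V*\rho\qquad\text{in }L^2([0,T]\times\T).
\]
\end{lemma}

\begin{proof}
(i) By \eqref{Vn}, $|V-V_n|\le\Lambda'/|z|+\widetilde W$ for some $\Lambda'$ and some majorant $\widetilde W$. Hence, for all $r$ and $M$,
\[
|V-V_n|\le\Lambda'\kappa_r+\widetilde W\mathbf 1_{\{\widetilde W>M\}}+|V-V_n|\wedge(\Lambda'/r+M).
\]
The contribution of the first term is uniformly small for small $r$, by \eqref{i2} and \eqref{thH}. That of the second is uniformly small for large $M$, by \eqref{i3}, H\"older's inequality in time and \eqref{tail}. For fixed $r$ and $M$, the third term tends to $0$ in $L^4_tL^{2d}_x$, and we use \eqref{i3} with exponent $2d$.

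(ii) Lower semicontinuity gives $\rho\in\mathcal A_L$. Since $\|\nu-k_\delta*\nu\|_1\lesssim\delta D(\nu)^{1/2}$ for $\nu\in\cP$, we have $\rho^k\to\rho$ in $L^1([0,T]\times\T)$. This proves the first convergence, and the second with $V_n$ in place of $V$. Part (i) completes the proof.
\end{proof}

\section{Analysis of the McKean--Vlasov PDE}\label{s:pde}
\begin{definition}
Let $0\le S\le T$, $g\in L^2([0,S]\times\T;\R^d)$ and $H(\rho_0)<\infty$. A weak solution of \eqref{sk} on $[0,S]$ is a path $\rho\in C([0,S];\cP)$ that starts from $\rho_0$, satisfies $\int_0^SD(\rho_t)\,dt<\infty$, and solves \eqref{sk} in the sense of distributions.
\end{definition}

By \eqref{i4}, a weak solution has $\|V*\rho\|_\rho<\infty$. By \eqref{e3}, its entropy is bounded. Conversely, a path from $\rho_0$ that solves $\partial_t\rho=\Delta\rho-\nabla\cdot(\rho b)$ with $\|b\|_\rho<\infty$ is a weak solution with $g=\sqrt\rho\,(b-V*\rho)$.

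Whenever $K_t(x-y)$ is $\mu\otimes\mu$-integrable, oddness gives
\begin{equation}\label{sym}
\int\nabla\varphi\cdot(K_t*\mu)\,d\mu=\frac12\iint\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\cdot K_t(x-y)\,\mu(dx)\mu(dy).
\end{equation}
The last integrand is bounded by $\Lambda\|\nabla^2\varphi\|_\infty$.

\subsection{Regularity of measure-valued solutions}
\begin{proposition}\label{p:reg}
Let $\mu\in C([0,S];\cP)$ satisfy $\mu_0=\rho_0$, $\sup_t\Theta_r(\mu_t)\le\eta$ for some $r$, and
\[
\int_0^S\!\!\iint(|K|+|W|)(t,x-y)\,\mu_t(dx)\mu_t(dy)\,dt<\infty .
\]
If $\partial_t\mu=\Delta\mu-\nabla\cdot(\mu(V*\mu+v))$ with $\|v\|_\mu<\infty$, then $\mu$ is a weak solution of \eqref{sk} with $g=\sqrt\mu\,v$.
\end{proposition}

\begin{proof}
We use the notation of Lemma \ref{l:ent}. For $\delta\le r/3$, put $D_\delta=D(\rho^\delta_t)$ and $J(\delta)=\int_0^S(1+D_\delta)\,dt$. By lower semicontinuity, it suffices to show that $J$ is bounded. The drift is integrable, so \eqref{e1} and \eqref{e2} give the crude bound
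\begin{equation}\label{crude}
J(\delta)\le C/\delta .
\end{equation}
We now split the right side of \eqref{e1} into four terms. Recall that $\Theta_r(\rho^\delta)\le\eta$.

\emph{The control} contributes at most $D_\delta^{1/2}\|v_t\|_{L^2(\mu_t)}$.

\emph{The kernel $K\mathbf 1_{\{|z|\le\delta\}}$.} By \eqref{sym}, \eqref{e2}, \eqref{k} and \eqref{i1}, it contributes at most
\[
\frac{C\Lambda}{\delta^{2}}\iint_{|x-y|\le\delta}\mu(dx)\mu(dy)\le\frac{C\Lambda}{\delta^{2}}\iint_{|x-y|\le3\delta}\rho^\delta(x)\rho^\delta(y)\le C\Lambda\eta\,(D_\delta+r^{-2}).
\]

\emph{The kernel $K\mathbf 1_{\{|z|>\delta\}}$.} If $|x-y|>\delta$, $x'\in B(x,\delta)$ and $y'\in B(y,\delta)$, then $|x'-y'|\le3|x-y|$. The drift at $x$ is therefore bounded by $C\Lambda(|\cdot|^{-1}*\rho^\delta)(x')$ for every $x'\in B(x,\delta)$. By \eqref{e2} and \eqref{i4}, the contribution is at most
\[
C\Lambda D_\delta^{1/2}\Big(\int\rho^\delta\,(|\cdot|^{-1}*\rho^\delta)^2\Big)^{1/2}\le C\Lambda D_\delta^{1/2}\big(\eta(1+D_\delta)+r^{-2}\big)^{1/2}.
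\]

\emph{The kernel $W$.} Let $\gamma=\frac12+\frac d{2p}=1-\frac1q<1$ and $\delta_j=2^{-j}\delta$. We compare both $\rho^{\delta_j}$ and $\rho^{\delta_{j+1}}$ with $k_{\delta_j}*k_{\delta_{j+1}}*\mu$. By \eqref{k} and \eqref{i3},
\[
\sum_{j\ge0}\|\rho^{\delta_{j+1}}-\rho^{\delta_j}\|_{p'}\le C\sum_{j\ge0}\delta_j(1+D_{\delta_j})^\gamma .
\]
By \eqref{crude}, the right side is finite for a.e. $t$. For such $t$, it bounds $\|\mu_t-\rho^\delta_t\|_{p'}$. Write $\mu=\rho^\delta+(\mu-\rho^\delta)$ and use \eqref{e2}, \eqref{i3} and $\|W_t*\mu\|_p\le\|W_t\|_p$. This gives
\[
\int|\nabla\psi^\delta|\,|W_t*\mu|\,d\mu\le C\|W_t\|_p\sum_{j\ge0}2^{-j}(1+D_{\delta_j})^\gamma .
\]

We integrate \eqref{e1} in time and absorb the small multiples of $D_\delta$. H\"older's inequality yields
\[
J(\delta)\le C+C\sum_{j\ge0}2^{-j}J(2^{-j}\delta)^\gamma,\qquad\delta\le r/3 .
\]
For $a>0$, the number $M_a=\sup_{\delta\le r/3}J(\delta)\min(1,\delta/a)$ is finite by \eqref{crude}. Since $J(2^{-j}\delta)\min(1,\delta/a)\le2^jM_a$, we obtain
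\[
M_a\le C+CM_a^\gamma\sum_{j\ge0}2^{-j(1-\gamma)} .
\]
Thus $M_a$ is bounded independently of $a$. Letting $a\to0$ shows that $J$ is bounded.
\end{proof}

\subsection{The entropy estimate below the critical mass}
\begin{proposition}\label{p:ent}
Let $m<m_c$ and $R\le r_0$. There is $C=C(V,T,m,R)$ such that every weak solution on $[0,S]$, $S\le T$, with $\sup_t\Theta_R(\rho_t)\le m$ satisfies
\[
\sup_{t\le S}H(\rho_t)+\int_0^SD(\rho_t)\,dt\le C\big(1+H(\rho_0)+\|g\|_{L^2}^2\big).
\]
\end{proposition}

If $\chi<2d$, we may take $m=1$. This is Theorem \ref{t:pde}.

\begin{proof}
\emph{Step 1: reduction to the kernel $K$.} Write the equation as
\[
\partial_t\rho=\Delta\rho-\nabla\cdot(\rho K*\rho)-\nabla\cdot j,\qquad j=\sqrt\rho\,g+\rho\,W*\rho .
\]
Extend it to $t\in[-1,0)$ by setting $\rho_t=e^{|t|\Delta}\rho_0$, $K=0$ and $j=2\nabla\rho$. Put $a(t)=\|j_t\|_1$ and $Y=\int_0^S(1+D(\rho_t))\,dt<\infty$. By \eqref{e3} for the heat flow and by \eqref{i3},
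\begin{equation}\label{a2}
\int_{-1}^Sa^2\,dt+\|W*\rho\|_\rho^2\le C\big(H(\rho_0)+\|g\|_{L^2}^2+Y^{d/p}\big).
\end{equation}
By \eqref{sym}, every smooth $\varphi$ satisfies
\begin{equation}\label{flux}
\Big|\frac d{ds}\int\varphi\rho_s\Big|\le C\|\nabla^2\varphi\|_\infty+\|\nabla\varphi\|_\infty\,a(s).
\end{equation}
For $t\in[0,S]$, let $a^*(t)=\sup_{0<h\le1}h^{-1}\int_{t-h}^ta(s)\,ds$.

\emph{Step 2: the virial argument.} We claim that there is $c_0\in(0,r_0]$, depending only on $K,m,R,\eta$, such that for $t\in[0,S]$,
\begin{equation}\label{claim}
r\le c_0\ \text{ and }\ \Theta_r(\rho_t)\ge\eta\quad\Longrightarrow\quad r\,a^*(t)\ge c_0 .
\end{equation}
Choose $\chi'>\chi$ with $\alpha:=2d-\chi'm>0$. Then choose $R_1\le R$ such that $-z\cdot K\le\chi'$ for $|z|\le R_1$. Let $\tau\le1/2$ be a small number to be fixed, and let $\beta=\tau^2$. In this step, $C$ depends only on $d$ and $\Lambda$.

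After a translation, $\rho_t(B(0,2r))\ge\eta$. The annuli $\{\beta\ell\le|x|<\ell/\beta\}$ with $\ell=2r\beta^{-2i-1}$, $0\le i<\lceil1/\beta\rceil$, are disjoint. One of them has $\rho_t$-mass at most $\beta$, and we fix the corresponding $\ell$. Then $\ell\le Ar$ with $A=A(\tau)$. We require $c_0\le R_1/(8A)$, so that $8\ell\le R_1$. It follows that
\[
M:=\rho_t(B(0,\beta\ell))\in[\eta,m].
\]
Consider the nonnegative functions
\[
\varphi(x)=|x/\ell|^2\zeta(x/\ell),\qquad\omega(x)=\zeta(x/2\ell)-\zeta(4x/\ell).
\]
The function $\omega$ equals $1$ on $\{\ell/2\le|x|\le2\ell\}$ and vanishes outside the chosen annulus. At time $t$ we have
\[
\int\varphi\rho_t\le5\beta,\qquad\int\omega\rho_t\le\beta,\qquad\Big|\int\zeta(x/\ell)\rho_t-M\Big|\le\beta .
\]
Suppose that $\int_{t-\tau\ell^2}^ta\le\beta\ell$. Applying \eqref{flux} to these three test functions, we find for $s\in[t-\tau\ell^2,t]$ that
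\begin{equation}\label{win}
\int\varphi\rho_s+\int\omega\rho_s+\big|\rho_s(B(0,\ell/2))-M\big|\le C\tau .
\end{equation}
In particular, $\ell^2\int\Delta\varphi\,\rho_s\ge2dM-C\tau$. Next, we multiply \eqref{sym} by $\ell^2$ and sort the pairs $(x,y)$.
\begin{itemize}
\item If both points lie in $B(0,\ell/2)$, the integrand, including the factor $\frac12$, is $(x-y)\cdot K(x-y)\ge-\chi'$. These pairs contribute at least $-\chi'M^2-C\tau$, where we may assume $\chi'\le\Lambda+1$.
\item Pairs with a point in $\{\ell/2\le|x|\le2\ell\}$ contribute $O(\tau)$, by \eqref{win}.
\item If $|x|<\ell/2$ and $|y|>2\ell$, the integrand is $O(|x|/\ell)=O(\varphi(x)^{1/2})$. These pairs and their transposes contribute $O(\sqrt\tau)$, by \eqref{win}.
\item The remaining pairs contribute nothing.
\end{itemize}
Since $2dM-\chi'M^2\ge\alpha\eta$, we conclude that
\[
\ell^2\frac d{ds}\int\varphi\rho_s\ge\alpha\eta-C\sqrt\tau-C\ell\,a(s).
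\]
Integrating over $[t-\tau\ell^2,t]$ and using $\varphi\ge0$, we get $5\tau^2\ge\tau(\alpha\eta-C\sqrt\tau)-C\tau^2$. We fix $\tau$ so small that this is false. Hence $\int_{t-\tau\ell^2}^ta>\beta\ell$, and so $a^*(t)\ge\tau/\ell\ge\tau/(Ar)$. This proves \eqref{claim}.

\emph{Step 3: conclusion.} For a.e. $t$, put $r(t)=c_0/(1+a^*(t))$. By \eqref{claim}, $\Theta_{r(t)}(\rho_t)<\eta$. We apply \eqref{i4} with this radius, and then the Hardy--Littlewood maximal theorem in $L^2$:
\[
\|K*\rho\|_\rho^2\le C\Lambda^2\eta\,Y+C'\int_0^S(1+a^*)^2dt\le C\Lambda^2\eta\,Y+C'+C'\int_{-1}^Sa^2dt .
\]
Here $C$ depends only on $d$. Together with \eqref{e3} and \eqref{a2}, this gives
\[
\sup_{t\le S}H(\rho_t)+Y\le C\Lambda^2\eta\,Y+C'\big(1+H(\rho_0)+\|g\|_{L^2}^2+Y^{d/p}\big).
\]
Both terms in $Y$ on the right can be absorbed, since $\eta$ is small, $d<p$ and $Y<\infty$.
\end{proof}

\begin{corollary}\label{c:good}
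Let $m<m_c$. The weak solutions in $\cO(m,R)$ with $H(\rho_0)\le L$ and $\|g\|_{L^2}^2\le L'$ form a compact subset of $\cX$.
\end{corollary}

\begin{proof}
By Proposition \ref{p:ent} and \eqref{i4}, they lie in one set $\mathcal A_{L''}$, and their fluxes are bounded in $L^2_tL^1_x$. They are therefore equicontinuous. If $\rho^k\to\rho$ in $\cX$ and $g^k\rightharpoonup g$ in $L^2$, Lemma \ref{l:cont}(ii) allows us to pass to the limit in \eqref{sk}.
\end{proof}

The controls of a given path form a closed affine subset of $L^2$. Hence the infimum in \eqref{rate} is attained when it is finite.

\subsection{Uniqueness without control}
The next result is used only for the law of large numbers.

\begin{proposition}\label{p:uniq}
For $g=0$, equation \eqref{sk} has at most one weak solution on $[0,S]$.
\end{proposition}

\begin{proof}
Let $\rho^1,\rho^2$ be weak solutions that agree up to time $t_0$. All time norms below are taken on $[t_0,t_0+h]$. The function $e(t)=\|\rho^1V*\rho^1-\rho^2V*\rho^2\|_1$ belongs to $L^2$.

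For $\hat p\in\{d,p\}$, put $s=(2\hat p)'$ and $\theta=d/(4\hat p)\in[0,\frac14]$. The operator $\nabla e^{t\Delta}:L^1\to L^s$ has norm $O(t^{-1/2-\theta})$. Duhamel's formula and HLS in time give
\[
\|\rho^1-\rho^2\|_{L^a_tL^s_x}\lesssim\|e\|_{L^{3/2}},\qquad\frac1a=\frac16+\theta .
\]
We also have $\|f_1\,(U_t*f_2)\|_1\lesssim n(t)\|f_1\|_s\|f_2\|_s$ in two cases. For $(U,\hat p,n)=(K,d,\Lambda)$ this is HLS, and for $(U,\hat p,n)=(W,p,\|W_t\|_p)$ it is Young's inequality. Since $\|\rho^i\|_s\lesssim(1+D(\rho^i))^\theta$, in both cases $n\|\rho^i\|_s\in L^c_t$ with $\frac1c=\frac12-\theta>0$. As $\frac1a+\frac1c=\frac23$, H\"older's inequality gives $\|e\|_{L^{3/2}}\le o(1)\|e\|_{L^{3/2}}$ as $h\to0$. Thus the solutions agree beyond $t_0$.
\end{proof}

\section{The controlled particle system}\label{s:con}
Fix $r$ with $\Theta_r(\rho_0)<\eta$, which holds for all small $r$ by \eqref{thH}. Let
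\[
\sigma^N:=T\wedge\inf\{t:\Theta_r(\mu_t^N)\ge\eta\},\qquad\hat\mu^N_t:=\mu^N_{t\wedge\sigma^N}.
\]
For large $N$ we have $\Theta_r(\mu^N_t)\le\eta$ on $[0,\sigma^N]$, and hence $\sigma^N<\tau^N$. If $\Theta_r(\hat\mu^N_T)<\eta$, then $\hat\mu^N=\mu^N$.

We consider measures $\Q^N\ll\PP$ under which, on $[0,\sigma^N]$,
\begin{equation}\label{con}
dX_i=\Big(\frac1N\sum_{j\ne i}V^N(t,X_i-X_j)+u_i\Big)dt+\sqrt2\,d\widetilde B_i .
\end{equation}
Here $\widetilde B$ is a $\Q^N$-Brownian motion and $u$ is progressively measurable. We write $\E$ for the expectation under $\Q^N$ and assume that
\begin{equation}\label{cost}
\E\,c^N\le L,\qquad\text{where}\quad c^N:=\frac1N\sum_i\int_0^{\sigma^N}|u_i|^2dt .
\end{equation}

\begin{lemma}\label{l:gir}
If $\cH(\Q^N|\PP)<\infty$, then \eqref{con} holds for some $u$ with $\E\,c^N\le\frac4N\cH(\Q^N|\PP)$.
\end{lemma}

\begin{proof}
Let $h$ be bounded and progressively measurable. The entropy inequality, applied to the exponential martingale of $h$, gives
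\[
\E\int h\cdot dB\le\cH(\Q^N|\PP)+\frac12\,\E\int|h|^2dt .
\]
By the Riesz theorem, $\E\int h\cdot dB=\E\int h\cdot\beta\,dt$ for some $\beta$ with $\frac12\E\int|\beta|^2dt\le\cH(\Q^N|\PP)$. By L\'evy's theorem, $B-\int\beta\,dt$ is a $\Q^N$-Brownian motion. Take $u=\sqrt2\beta$.
\end{proof}

\subsection{An occupation estimate for pairs}
We use two spaces of the form $L^a_tL^b_x$ with $1<a,b<\infty$ and $\frac db+\frac2a=\frac32$:
\[
E_1=\begin{cases}L^{2q/3}_tL^{2p/3}_x,&p<\infty,\\ L^2_tL^{2d}_x,&p=\infty,\end{cases}\qquad\qquad E_2=L^8_tL^{4d/5}_x .
\]
Every majorant belongs to $E_1$, and $1/|z|$ belongs to $E_2$.

\begin{proposition}\label{p:kry}
Assume \eqref{con} and \eqref{cost}. There is $C$, independent of $N$, such that for $E\in\{E_1,E_2\}$ and all Borel $f\ge0$,
\[
\pi(f):=\E\int_0^{\sigma^N}\frac1{N^2}\sum_{i\ne j}f(t,X_i-X_j)\,dt\le C\|f\|_E .
\]
\end{proposition}

\begin{proof}
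If $p<\infty$, let $W'=W^N\mathbf 1_{\{\overline W>n\}}$, with $n$ to be chosen. If $p=\infty$, let $W'=0$. Let $K'=K^N\mathbf 1_{\{|z|\le r\}}$. The drift of $X_i$ is
\[
b_i=\frac1N\sum_{k\ne i}(K'+W')(t,X_i-X_k)+v_i,\qquad\E\,\frac1N\sum_i\int_0^{\sigma^N}|v_i|^2dt\le L',
\]
where $L'$ depends on $L,r,n$ but not on $N$. By Definition \ref{d:part}(a), we may stop earlier so that $P:=\pi(|W'|^{3/2})$ is finite. This extra stopping is removed at the end by monotone convergence.

The time marginal of $\pi$ is bounded by Lebesgue measure. Therefore
\[
\Gamma_\delta:=\sup\{\pi(k_\delta*f):\ f\ge0,\ \|f\|_E\le1\}<\infty .
\]
The measure $\pi$ is even in $z$, so we may restrict this supremum to smooth even $f$. For such $f$, let $h$ solve $\partial_th+2\Delta h=-f$, $h(T)=0$. Let $G$ be the spatial Hardy--Littlewood maximal function of $|\nabla^2h|$. Then
\begin{equation}\label{heat}
\|h\|_\infty+\|G\|_E+\big\||\nabla h|^3\big\|_E\le C(d,p,T).
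\end{equation}
The first bound holds because $\frac db+\frac2a<2$. The second follows from maximal $L^a_tL^b_x$ regularity of the heat equation and the maximal theorem. For the third, $\nabla e^{2t\Delta}:L^b\to L^{3b}$ has norm $O(t^{-1+2/(3a)})$, and convolution with this function maps $L^a$ to $L^{3a}$ by HLS.

Put $h^\delta=k_\delta*h$ and $G^\delta=k_\delta*G$. Both are even in $z$. We convolve the standard inequality $|\nabla h(z)-\nabla h(z')|\le C|z-z'|(G(z)+G(z'))$ with $k_\delta$, and then specialize to $z'=-z$. This gives
\begin{equation}\label{haj}
|\nabla h^\delta(z)-\nabla h^\delta(z')|\le C|z-z'|\big(G^\delta(z)+G^\delta(z')\big),\qquad|\nabla h^\delta(z)|\le C|z|\,G^\delta(z).
\end{equation}
By \eqref{heat} and Jensen's inequality,
\[
\pi(G^\delta)+\pi(|\nabla h^\delta|^3)\le C\,\Gamma_\delta .
\]

It\^o's formula for $N^{-2}\sum_{i\ne j}h^\delta(t,X_i-X_j)$ yields
\[
\pi(k_\delta*f)\le2\|h\|_\infty+\E\int_0^{\sigma^N}\frac2{N^2}\sum_{i\ne j}\nabla h^\delta(X_i-X_j)\cdot b_i\,dt .
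\]
By H\"older's inequality, the terms $v_i$ and $W'$ contribute at most
\[
2\sqrt{L'}\,\pi(|\nabla h^\delta|^2)^{1/2}+2P^{2/3}\pi(|\nabla h^\delta|^3)^{1/3}\le C\big(\sqrt{L'}+P^{2/3}\big)\Gamma_\delta^{1/3}.
\]
Since $\nabla h^\delta(0)=0$ and $K'$ is odd, the integrand coming from $K'$ equals
\[
\frac1{N^3}\sum_{i\ne k}\sum_{j}\big(\nabla h^\delta(X_i-X_j)-\nabla h^\delta(X_k-X_j)\big)\cdot K'(X_i-X_k).
\]
We use the first bound in \eqref{haj} when $j\notin\{i,k\}$, and the second when $j\in\{i,k\}$. In both cases the summand is bounded in absolute value by
\[
C\Lambda\,\mathbf 1_{\{|X_i-X_k|\le r\}}\big(G^\delta(X_i-X_j)\mathbf 1_{\{j\ne i\}}+G^\delta(X_k-X_j)\mathbf 1_{\{j\ne k\}}\big).
\]
Before $\sigma^N$, each particle has at most $\eta N$ particles within distance $r$. Hence $K'$ contributes at most $C\Lambda\eta\,\pi(G^\delta)$. Altogether,
\[
\Gamma_\delta\le C+C\Lambda\eta\,\Gamma_\delta+C\big(\sqrt{L'}+P^{2/3}\big)\Gamma_\delta^{1/3}.
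\]
Since $\eta$ is small, $\Gamma_\delta\le C_1(1+L'^{3/4}+P)$ with $C_1=C_1(d,p,T)$. Letting $\delta\to0$, we obtain
\begin{equation}\label{pre}
\pi(f)\le C_1(1+L'^{3/4}+P)\|f\|_E
\end{equation}
for continuous $f\ge0$. Thus $\pi$ has a density in the dual of $E$, and \eqref{pre} holds for all Borel $f\ge0$.

If $p=\infty$, then $P=0$ and we are done. If $p<\infty$, take $E=E_1$ and $f=|W'|^{3/2}$, so that $\|f\|_{E_1}=\|W'\|_{L^q_tL^p_x}^{3/2}$. By \eqref{tail}, we can choose $n$ independently of $N$ so that $C_1\|f\|_{E_1}\le\frac12$. Then $P\le1+L'^{3/4}$, and \eqref{pre} gives the result.
\end{proof}

\subsection{Tightness and limit points}
\begin{proposition}\label{p:lim}
Assume \eqref{con} and \eqref{cost}. The laws of $(\hat\mu^N,\sigma^N,c^N)$ under $\Q^N$ are tight on $\cX\times[0,T]\times[0,\infty)$. Let $(\mu,\sigma,c)$ be the limit in law along a subsequence. Then $\E\,c\le\liminf\E\,c^N$ along this subsequence, and almost surely:
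\begin{enumerate}
\item[(a)] $\mu$ is constant after $\sigma$, $\sup_t\Theta_r(\mu_t)\le\eta$, and either $\sigma=T$ or $\Theta_r(\mu_T)=\eta$;
\item[(b)] $\mu$ is a weak solution of \eqref{sk} on $[0,\sigma]$ for some $g$ with $\|g\|_{L^2}^2\le c$.
\end{enumerate}
Suppose in addition that $u_i=(b-V_n*\mu^N)(t,X_i)$, with fixed $n$ and $b\in L^2_tC^1_x$. Then (b) holds with $g=\sqrt\mu\,(b-V_n*\mu)$, and $c=\|g\|_{L^2}^2$.
\end{proposition}

\begin{proof}
By dominated convergence, $K^N$ and $K_l$ converge to $K$ in $E_2$, while $W^N$ and $W_l$ converge to $W$ in $E_1$. Proposition \ref{p:kry} therefore gives
\begin{equation}\label{app}
\lim_{l\to\infty}\limsup_{N\to\infty}\pi(|V^N-V_l|)=0 .
\end{equation}
For a smooth $\varphi$ on $[0,T]\times\T$ and a kernel $U$, put
\[
\Phi^U_t(\mu,\varphi)=\int\varphi_t\,d\mu_t-\int\varphi_0\,d\mu_0-\int_0^t\!\!\int\big(\partial_s\varphi+\Delta\varphi+\nabla\varphi\cdot U*\mu_s\big)d\mu_s\,ds .
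\]
By It\^o's formula, for $t\le\sigma^N$,
\begin{equation}\label{ito}
\Phi_t^{V_l}(\hat\mu^N,\varphi)=\int_0^t\frac1N\sum_i\nabla\varphi(s,X_i)\cdot u_i\,ds+\mathcal R^{N,l}_t .
\end{equation}
The remainder consists of a martingale with bracket $O(1/N)$, a diagonal term $O_l(1/N)$, and a term controlled by \eqref{app}. Hence
\[
\lim_{l\to\infty}\limsup_{N\to\infty}\E\sup_{t\le\sigma^N}|\mathcal R_t^{N,l}|=0 .
\]
The control term in \eqref{ito} is $\frac12$-H\"older in time, with constant $\|\nabla\varphi\|_\infty\sqrt{c^N}$. So $\int\varphi\,d\hat\mu^N$ is tight in $C([0,T])$ for each $\varphi$. Since $\cP$ is compact, tightness follows. The bound on $\E\,c$ is Fatou's lemma, and (a) is a closed condition.

The estimate of Proposition \ref{p:kry} passes to the limit for continuous $f$, and then extends to Borel $f\ge0$:
\begin{equation}\label{klim}
\E\int_0^\sigma\!\!\iint f(t,x-y)\,\mu_t(dx)\mu_t(dy)\,dt\le C\|f\|_E .
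\end{equation}
In particular, the integrability hypothesis of Proposition \ref{p:reg} holds almost surely.

At $t=\sigma^N$, the control term in \eqref{ito} is at most $\sqrt{c^N}\|\nabla\varphi\|_{\hat\mu^N}$, the norm being taken on $[0,\sigma^N]$. This norm and $\Phi^{V_l}_\sigma(\mu,\varphi)$ are continuous functions of $(\mu,\sigma)$. We let $N\to\infty$, and then $l\to\infty$ using \eqref{klim}. Almost surely,
\[
|\Phi^V_\sigma(\mu,\varphi)|\le\sqrt c\,\|\nabla\varphi\|_\mu
\]
for a countable dense set of $\varphi$, hence for all smooth $\varphi$. By the Riesz theorem, $\mu$ solves $\partial_t\mu=\Delta\mu-\nabla\cdot(\mu(V*\mu+v))$ on $[0,\sigma]$ for some $v$ with $\|v\|_\mu^2\le c$. Proposition \ref{p:reg} gives (b).

In the feedback case, $c^N$ and the control term in \eqref{ito} are themselves continuous functions of $(\hat\mu^N,\sigma^N)$. We may then take $v=b-V_n*\mu$.
\end{proof}

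\section{Proof of the large deviation principle}\label{s:ldp}
We prove Theorem \ref{t:super}(i). If $\chi<2d$, then $1<m_c$ and $\cO(1,r_0)=\cX$. Theorem \ref{t:main} therefore follows, the compactness of the sublevel sets being Corollary \ref{c:good}.

\subsection{The upper bound}
Let $F\subset\cO(m,R)$ be closed, with $m<m_c$. Suppose that $\frac1N\log\PP(\mu^N\in F)\to-\lambda>-\infty$ along a subsequence. Let $\Q^N=\PP(\,\cdot\,|\,\mu^N\in F)$, so that $\cH(\Q^N|\PP)/N\to\lambda$.

For each small $r$, Lemma \ref{l:gir} and Proposition \ref{p:lim} provide a limit point $(\mu,\sigma,c)$ with $\E\,c\le4\lambda$. The paths $\hat\mu^N$, and hence $\mu$, lie in the closed set
\[
\cO(m,R)\cap\big(F\cup\{\Theta_r(\mu_T)=\eta\}\big).
\]
If $\Theta_r(\mu_T)<\eta$, then $\sigma=T$ and $\mu\in F$, so $c\ge4\inf_FI$. If $\Theta_r(\mu_T)=\eta$, then \eqref{thH} and Proposition \ref{p:ent} give $\eta\log(1/r)\le C(1+c)$, with $C$ independent of $r$. Consequently
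\[
4\lambda\ge\min\Big\{4\inf_FI,\ C^{-1}\eta\log(1/r)-1\Big\}.
\]
Letting $r\to0$ proves \eqref{UB}.\qed

\subsection{The lower bound}
Let $G$ be open, and let $\rho\in G$ be a weak solution with control $g$. Put $b=V*\rho+g/\sqrt\rho$ on $\{\rho>0\}$. Then $\partial_t\rho=\Delta\rho-\nabla\cdot(\rho b)$ and $\|b\|_\rho<\infty$. It suffices to prove that
\begin{equation}\label{goal}
\liminf_{N\to\infty}\frac1N\log\PP(\mu^N\in G)\ge-\frac14\|b-V*\rho\|_\rho^2 .
\end{equation}

\emph{Step 1: reduction to $b\in L^2_tC^1_x$.} Define $\tilde\rho^\delta$ and $b^\delta$ by
\[
(\tilde\rho^\delta_t,\ \tilde\rho^\delta_tb^\delta_t)=\begin{cases}(e^{t\Delta}\rho_0,\ 0),&t\le\delta,\\ \big(e^{\delta\Delta}\rho_{t-\delta},\ e^{\delta\Delta}(\rho b)_{t-\delta}\big),&t>\delta .\end{cases}
\]
Then $\tilde\rho^\delta$ starts from $\rho_0$ and solves the Fokker--Planck equation with drift $b^\delta\in L^2_tC^1_x$. Moreover, $\tilde\rho^\delta\to\rho$ in $\cX$. By convexity, $\|b^\delta\|_{\tilde\rho^\delta}\le\|b\|_\rho$. By \eqref{e3}, all these paths lie in one set $\mathcal A_L$, so Lemma \ref{l:cont}(ii) applies.

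Any weak $L^2$ limit $h$ of $\sqrt{\tilde\rho^\delta}\,b^\delta$ satisfies $\sqrt\rho\,h=\rho b$. The bound on the norms then forces $h=\sqrt\rho\,b$ and strong convergence. Thus
\[
\|b^\delta-V*\tilde\rho^\delta\|_{\tilde\rho^\delta}\to\|b-V*\rho\|_\rho ,
\]
and we may assume that $b\in L^2_tC_x^1$.

\emph{Step 2: the equation with feedback.} Let $H_1=H(\rho_0)+\int_0^T\|b_t\|_\infty^2dt+1$. By \eqref{thH}, we can fix $r$ such that $H(\nu)\le H_1$ implies $\Theta_r(\nu)<\eta$. Let $\mathcal S_n$ be the set of pairs $(\mu,\sigma)$ with the following properties. They satisfy Proposition \ref{p:lim}(a), $\mu_0=\rho_0$, $\int_0^\sigma D(\mu_t)\,dt<\infty$, and on $[0,\sigma]$
\begin{equation}\label{fb}
\partial_t\mu=\Delta\mu-\nabla\cdot\big(\mu\,(b+(V-V_n)*\mu)\big).
\end{equation}
We combine \eqref{e3} with \eqref{i4} for $U=V-V_n$, using \eqref{Vn} and $\Theta_r(\mu_t)\le\eta$. After absorption, this shows that these paths, restricted to $[0,\sigma]$, lie in one set $\mathcal A_L$ independent of $n$. By Lemma \ref{l:cont}(i), $\|(V-V_n)*\mu\|_\mu\to0$ uniformly on $\mathcal S_n$. For large $n$, \eqref{e3} then gives $H(\mu_\sigma)\le H_1$. Hence $\Theta_r(\mu_T)<\eta$ and $\sigma=T$.

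Any sequence with $(\mu^n,T)\in\mathcal S_n$ is equicontinuous. Its limit points solve $\partial_t\mu=\Delta\mu-\nabla\cdot(\mu b)$ with initial datum $\rho_0$. This linear equation has a unique solution in $\cX$, because $b\in L^2_tC^1_x$. So $\mu^n\to\rho$, and Lemma \ref{l:cont} gives $\|b-V_n*\mu^n\|_{\mu^n}\to\|b-V*\rho\|_\rho$.

Given $\iota>0$, we may therefore fix $n$ such that every element of $\mathcal S_n$ satisfies
\begin{equation}\label{Sn}
\mu\in G,\qquad\Theta_r(\mu_T)<\eta,\qquad\|b-V_n*\mu\|_\mu^2\le\|b-V*\rho\|_\rho^2+\iota .
\end{equation}

\emph{Step 3: change of measure.} Let $u_i=(b-V_n*\mu^N)(t,X_i)$ and
\[
\frac{d\Q^N}{d\PP}=\exp\Big(\frac1{\sqrt2}\sum_i\int_0^{\sigma^N}u_i\cdot dB_i-\frac N4c^N\Big).
\]
The variables $c^N$ are bounded by a constant. By Girsanov's theorem, \eqref{con} holds and $\cH(\Q^N|\PP)=\frac N4\E\,c^N$. By Proposition \ref{p:lim}, every limit point lies in $\mathcal S_n$ almost surely. The first two conditions in \eqref{Sn} are open, so
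\[
\Q^N(\mu^N\in G)\to1,\qquad\limsup_{N\to\infty}\E\,c^N\le\|b-V*\rho\|_\rho^2+\iota .
\]
The entropy inequality $\log\PP(A)\ge-(\cH(\Q^N|\PP)+\log2)/\Q^N(A)$ now gives \eqref{goal}, since $\iota$ is arbitrary.\qed

\subsection{Two consequences}
\begin{corollary}\label{c:lln}
Suppose that \eqref{sk} with $g=0$ has a weak solution $\bar\rho$ on $[0,T]$. This is always the case if $\chi<2d$. Then, for every $\delta>0$,
\[
\limsup_{N\to\infty}\frac1N\log\PP\Big(\sup_{t\le T}\mathcal W_1(\mu^N_t,\bar\rho_t)\ge\delta\Big)<0 .
\]
\end{corollary}

\begin{proof}
If $\chi<2d$, then \eqref{UB} with $F=\cX$ and Corollary \ref{c:good} show that $I$ has a zero. This gives existence.

Choose $r$ with $\sup_t\Theta_r(\bar\rho_t)<\eta$. Suppose that the event in question has probability $e^{-o(N)}$ along a subsequence, and condition on it. Proposition \ref{p:lim} gives a limit point with $c=0$. By Proposition \ref{p:uniq}, $\mu=\bar\rho$ on $[0,\sigma]$. Hence $\Theta_r(\mu_T)<\eta$ and $\sigma=T$. So $\mu^N\to\bar\rho$ in probability under the conditioned measures, which is a contradiction.
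\end{proof}

\begin{corollary}
Let $\chi<2d$. Instead of Definition \ref{d:part}(b), assume that the initial positions are independent with a common bounded density $f_0$. Then \eqref{LB} and \eqref{UB} hold with the rate function $\cH(\rho(0)|f_0)+I_{\rho(0)}(\rho)$, where $I_\nu$ denotes \eqref{rate} with initial datum $\nu$.
\end{corollary}

\begin{proof}
Let $A_N=\{\mathcal W_1(\mu_0^N,\nu)\le\delta_N\}$ with $\delta_N\to0$. If $\cH(\nu|f_0)<\infty$, then $H(\nu)<\infty$, and Theorem \ref{t:main} applies under $\PP(\cdot|A_N)$. By Sanov's theorem,
\[
\limsup_{N\to\infty}\frac1N\log\PP(A_N)\le-\cH(\nu|f_0),
\]
with convergence and equality if $\delta_N\to0$ slowly enough. This proves the lower bound.

For the upper bound, suppose that $\PP(\mu^N\in F)=e^{-N(\lambda+o(1))}$ along a subsequence. Cover the compact space $\cP$ by finitely many small balls and use a diagonal argument. Along a further subsequence, there are $\nu$ and $\delta_N\to0$ with $\PP(A_N\cap\{\mu^N\in F\})=e^{-N(\lambda+o(1))}$. Hence $\cH(\nu|f_0)<\infty$ and $\lambda\ge\cH(\nu|f_0)+\inf_FI_\nu$.
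\end{proof}

\section{Applications to collapse in the Keller--Segel system}\label{s:col}
\subsection{The cost of collapse}
\begin{proof}[Proof of Theorem \ref{t:super}(ii)]
The function $\cJ(m,r)$ is nondecreasing in $m$ and nonincreasing in $r$. Let $0<m'<m<m_c$, fix $R$, and consider a weak solution with $\Theta_r(\rho_S)>m'$. Either $\Theta_R(\rho_t)>m$ for some $t\le S$, or Proposition \ref{p:ent} and \eqref{thH} apply. Thus
\begin{equation}\label{Jmm}
\cJ(m',r)\ge\min\big\{\cJ(m,R),\ C^{-1}m'\log(1/r)-1\big\},
\end{equation}
with $C$ independent of $r$. Letting $r\to0$ and then $R\to0$ shows that $\cJ$ does not depend on $m$.

Let $A_N=\{\sup_t\Theta_r(\mu^N_t)>m\}$. The lower bound \eqref{LB}, applied on each interval $[0,S]$, gives
\[
\liminf_{N\to\infty}\frac1N\log\PP(A_N)\ge-\cJ(m,r).
\]
For the converse, take $\eta<m$ and $r$ small, and condition on $A_N$. Then $\Theta_r(\hat\mu^N_T)=\eta$. Every limit point in Proposition \ref{p:lim} has $\Theta_r(\mu_\sigma)=\eta$, and hence $c\ge4\cJ(\eta/2,r)$. As in the proof of the upper bound,
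\[
\limsup_{N\to\infty}\frac1N\log\PP(A_N)\le-\cJ(\eta/2,r).
\]
Both bounds tend to $-\cJ$ as $r\to0$.
\end{proof}

By Corollary \ref{c:lln}, $\cJ>0$ whenever the uncontrolled equation has a weak solution on $[0,T]$.

\subsection{Sharpness of the threshold}
\begin{proof}[Proof of Theorem \ref{t:super}(iii)]
If $\chi<2d$, then \eqref{Jmm} with $m=1$ gives $\cJ=\infty$. Now let $\chi\ge2d$, so that $m_c\le1$. We construct a path that collapses at finite cost.

Let $U(x)=c_d(1+|x|^2)^{-d}$ be the density on $\R^d$ of the stereographic projection of the uniform probability measure on the sphere. It is the optimizer of the logarithmic HLS inequality \cite{CL}. The chordal distance between the points of the sphere corresponding to $x$ and $y$ is
\[
2|x-y|\,(1+|x|^2)^{-1/2}(1+|y|^2)^{-1/2}.
\]
By rotation invariance of the sphere, $\log|\cdot|*U-\frac12\log(1+|x|^2)$ is constant. For $U_\lambda=\lambda^{-d}U(\cdot/\lambda)$ this gives
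\begin{equation}\label{bub}
-2d\,\frac z{|z|^2}*U_\lambda=-\frac{2d\,x}{\lambda^2+|x|^2}=\nabla\log U_\lambda .
\end{equation}

Let $\xi=\zeta(\cdot/r_0)$, and let $\vartheta$ be the probability density on $\T$ proportional to $|x|^2$. For $t\in[T/2,T)$, put $\lambda=1-t/T$ and
\[
\rho=\rho^{(1)}+\rho^{(2)},\qquad\rho^{(1)}=m_c\,\xi^2U_\lambda,\qquad\rho^{(2)}=\alpha\vartheta,\qquad\alpha=1-\int\rho^{(1)}\ge C^{-1}\lambda^d .
\]
The function $(1-\xi^2)U_\lambda$ is bounded in $L^1\cap L^\infty(\R^d)$, uniformly in $\lambda$. Since $\chi m_c=2d$, \eqref{bub} yields
\[
V*\rho=-\frac{2d\,x}{\lambda^2+|x|^2}+O(1)\quad\text{on }\T .
\]
Hence $\nabla\log\rho^{(1)}-V*\rho=2\nabla\xi/\xi+O(1)$ and $|\nabla\log\rho^{(2)}-V*\rho|\le C/|x|$. It follows that
\begin{equation}\label{dis}
\sum_{i=1,2}\int\rho^{(i)}\,|\nabla\log\rho^{(i)}-V*\rho|^2\le C .
\end{equation}

Next, $\partial_tU_\lambda=-\nabla\cdot(\frac{\lambda'}\lambda xU_\lambda)$, so
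\[
\partial_t\rho+\nabla\cdot\Big(\frac{\lambda'}{\lambda}x\rho^{(1)}\Big)=m_c\frac{\lambda'}\lambda U_\lambda\,x\cdot\nabla\xi^2+\alpha'\vartheta=:e .
\]
The function $e$ has mean zero and Lipschitz norm $O(\lambda^{d-1})$. Put $j=\nabla\Delta^{-1}e(0)-\nabla\Delta^{-1}e$. Then $\nabla\cdot j=-e$, and Schauder estimates give $|j(x)|\le C\lambda^{d-1}|x|$. The path $\rho$ solves \eqref{sk} with
\[
\sqrt\rho\,g=\nabla\rho-\rho\,V*\rho+\frac{\lambda'}\lambda x\rho^{(1)}+j .
\]
We use \eqref{dis} and the inequality $|a_1+a_2|^2/\rho\le\sum_i|a_i|^2/\rho^{(i)}$ to obtain
\[
\|g_t\|_{L^2}^2\le C+C\int\frac{|x|^2}{\lambda^2}\rho^{(1)}+C\int\frac{|j|^2}{\alpha\vartheta}\le C\big(1+\log(1/\lambda)+\lambda^{d-2}\big).
\]
This is integrable on $[T/2,T)$.

On $[0,T/2]$ we join $\rho_0$ to $\rho_{T/2}$ in three stages: the heat flow from $\rho_0$, a linear interpolation between smooth positive densities, and the time-reversed heat flow ending at $\rho_{T/2}$. Both endpoints have finite entropy. So this path has a drift $b$ with $\|b\|_\rho<\infty$, and its cost is finite.

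The resulting path is a weak solution on $[0,S]$ for every $S<T$, with cost bounded uniformly in $S$. For every $r$ we have $\liminf_{S\uparrow T}\Theta_r(\rho_S)\ge m_c$. Hence $\cJ<\infty$.

Finally, suppose that the conclusion of Theorem \ref{t:main} held. As $r\downarrow0$, the closed sets $\{\sup_t\Theta_r(\mu_t)\ge m\}$ decrease to a set on which $I=\infty$, by \eqref{thH}. By compactness of the sublevel sets, the infimum of $I$ over these sets would tend to $\infty$. Then \eqref{UB} and part (ii) would give $\cJ=\infty$, a contradiction.
\end{proof}

\end{document}
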